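\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\HF}{\mathrm{H}\mathbb{F}}
\newcommand{\BPn}{BP\langle n\rangle}
\newcommand{\dq}{/\!\!/}
\newcommand{\mc}{\mathcal}
\newcommand{\oo}{\overline}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Commutative $MU$-algebras that split into\\ truncated Brown--Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every prime $p$ and every height $n$ there is a commutative $MU$-algebra with polynomial homotopy groups whose underlying spectrum is a finite type wedge of even suspensions of $\BPn$.
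It is related to $\BPn$ as $MU$ is related to $BP$, and it exists even though $\BPn$ is not an $E_\infty$-ring for $n\geq 4$.
The construction rests on an extension theorem for cosimplicial even ring spectra and a vanishing theorem for the stack of formal groups of height at most $n$.
As an application, the closure condition that Dyer--Lashof operations impose on the ideals $(v_j: j\in J)$ becomes sufficient for commutativity once polynomial generators may be adjoined.
\end{abstract}

\tableofcontents

\section{Introduction}

Forming a quotient is one of the simplest constructions in commutative algebra, and one of the hardest to carry over to commutative ring spectra.
Every regular sequence in $MU_*$ defines an $MU$-module, but power operations usually prevent this module from being a commutative $MU$-algebra.
Tilson \cite{Tilson} made this precise by computing Dyer--Lashof operations in $\pi_*(\HF_p\wedge_{MU}\HF_p)$.
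There the class attached to $v_{i+1}$ is an operation on the class attached to $v_i$.
So a commutative quotient that kills one of these generators must kill all the later ones, at least modulo decomposables.

The basic quotients that pass this test are the truncated Brown--Peterson spectra $\BPn$, with $\pi_*\BPn=\Zp[v_1,\ldots,v_n]$.
They fail finer tests.
Lawson \cite{Lawson} and Senger \cite{Senger} proved that $\BPn$ is not a commutative $MU$-algebra for $n\geq 3$, and is not a commutative ring spectrum at all for $n\geq 4$.
They proved the same for $BP$.
For $BP$ there is a familiar remedy: $MU_{(p)}$ is commutative, its homotopy is polynomial over $BP_*$, and it is a wedge of suspensions of $BP$.
Our main result provides the same remedy at every finite height.

\begin{thm*}[Main Theorem]
Let $p$ be a prime and $n\geq 0$.
There is a commutative $MU$-algebra $R$ with
\[
\pi_*R=\Zp[v_1,\ldots,v_n][y_1,y_2,\ldots],
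\]
where the $y_i$ have positive even degrees, with finitely many in each degree, and $v_m\in(p,v_1,\ldots,v_n)$ for all $m>n$.
There is an equivalence of spectra
\[
R\simeq\bigvee_{\alpha}\Sigma^{|y^\alpha|}\BPn,
\]
indexed by the monomials $y^\alpha$ in the $y_i$.
\end{thm*}

Thus the obstructions of Lawson and Senger disappear after a polynomial extension.
The closure condition does not disappear, and it is the only condition that remains.
Put $v_0=p$.
For $J\subset\{0,1,2,\ldots\}$, write $BP/J$ for the quotient of $BP$ by the $v_j$ with $j\in J$.

\begin{cor*}
There is a commutative $MU$-algebra of the form $BP/J\vee\bigvee_\alpha\Sigma^{k_\alpha}BP/J$, with all $k_\alpha>0$, if and only if $j\in J$ implies $j+1\in J$.
\end{cor*}

It also follows that the $\BPn$-based Adams spectral sequence of a commutative ring spectrum comes from a filtered commutative ring spectrum, at all heights and primes.

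The idea of the construction is geometric.
Let $\mc{M}_n$ be the stack of formal groups of height at most $n$.
Its complement in the stack of all formal groups has codimension $n+1$.
Hence negative powers of the line bundle $\omega$ have no cohomology on $\mc{M}_n$ below degree $n$, just as on projective $n$-space.
This says that $p,v_1,\ldots,v_n$ behaves like a regular sequence on the derived ring of sections of the positive powers of $\omega$.
Morava $E$-theory lets us realize this derived ring by a cosimplicial commutative ring spectrum.
We then remove its higher cohomology by polynomial extensions, which preserve regularity, and totalize.

To see that the result is polynomial and splits, we need one more degree of vanishing than the codimension gives.
This is the main computation of the paper.

\begin{thm*}[Gap Theorem]
Let $n\geq 2$ and $d=\sum_{i=1}^n(p^i-1)$.
The comodule $BP_*/(p,v_1^\infty,\ldots,v_n^\infty)$ has no nonzero primitives in degree $2k$ for $-d<k\leq 0$.
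It has finitely many primitives in each positive degree.
\end{thm*}

The lower bound is sharp, since $1/(v_1\cdots v_n)$ is a primitive of degree $-2d$.

\subsection{Outline}
Section \ref{sec:cosimplicial} sets up the algebra of cosimplicial graded rings and builds finite type models of cosimplicial ring spectra.
Section \ref{sec:extension} proves the Extension Theorem, which removes higher cohomology.
Section \ref{sec:computations} proves the Gap Theorem, by factoring additive polynomials into linear factors and computing on the resulting toric variety.
It is independent of the two sections before it.
Section \ref{sec:ring} proves the Main Theorem, and Section \ref{sec:applications} gives the applications.

\subsection{Conventions}
Everything is $p$-local, and diagrams are taken in $\infty$-categories.
Commutative ring spectra are $E_\infty$-rings.
One is \emph{connected} if it is connective with $\pi_0=\Zp$.
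A spectrum $X$ is \emph{even} if its odd homotopy groups vanish.
We then write $X_k=\pi_{2k}X$ and call $k$ the \emph{weight}.
\emph{Finite type} means finitely generated in each degree.
For cosimplicial objects, all of these words are meant levelwise.

Complexes are graded cohomologically.
A complex is \emph{coconnective} if it has no cohomology in negative degrees, and \emph{discrete} if it has cohomology only in degree $0$.
Tensor products are derived.

We use Hazewinkel's $v_i$, and regard $\BPn$ as a regular quotient of $MU$ in $MU$-modules.
We write $I_m=(v_0,\ldots,v_{m-1})$.
The case $n=0$ of the Main Theorem is given by $\mathrm{H}\Zp\wedge MU$, so we fix $n\geq 1$ and put
\[
I=I_{n+1},\qquad d=\sum_{i=1}^n(p^i-1).
\]
The stack of formal groups over $\Zp$ is $\mc{M}$, and $\oo{\mc{M}}_n$ is the reduction of $\mc{M}_n$ modulo $p$.

\subsection{Relation to other work}
At heights at most $2$, commutative substitutes for $\BPn$ come from $K$-theory and elliptic cohomology.
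Commutative forms of $BP\langle 2\rangle$ itself were constructed by Lawson and Naumann at $p=2$ \cite{LN} and by Hill and Lawson at $p=3$ \cite{HL}.
At all heights, Hahn and Wilson constructed $E_3$-forms of $\BPn$ \cite{HW}.
The connective cover of Morava $E$-theory is commutative, but $p,v_1,\ldots,v_n$ is not a regular sequence on its homotopy when $n\geq 2$.
We know of no published construction of a connective commutative ring spectrum that is a wedge of suspensions of $\BPn$ with $n\geq 3$.

Several of our tools are borrowed.
Attaching even cells to kill odd homotopy is Priddy's method \cite{Priddy}, which Baker adapted to commutative ring spectra \cite{Baker}.
The use of Wilson spaces to make polynomial extensions of even commutative ring spectra is due to Hahn, Raksit and Wilson \cite{HRW}.
Obtaining a regular sequence by killing cohomology is in the spirit of Hochster and Huneke \cite{HH}.
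Our use of coconnective algebras is guided by To\"en's affine stacks \cite{Toen}.
The comparison of $\mc{M}$ with $\mc{M}_n$ below cohomological degree $n$ is due to Hovey and Strickland \cite{HS}.
For $n=2$, the Gap Theorem concerns groups closely related to those computed by Miller, Ravenel and Wilson \cite{MRW}.

\section{Cosimplicial Rings and Complexes}
\label{sec:cosimplicial}
In this section we collect the formal properties of totalization that we need.
We then explain how to attach cells to cosimplicial objects without losing finite type.

\subsection{Basic definitions}
Let $X$ be a cosimplicial object in the weight graded derived category of $\Zp$.
We write $\Gamma X$ for its totalization.
In each weight, all of our cosimplicial objects have cohomology in a bounded range of degrees that is independent of the level, and we assume this from now on.
If $X$ is levelwise discrete, then $\Gamma X$ is its normalized cochain complex, which is coconnective.

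For an even cosimplicial spectrum $X$ we abbreviate $\Gamma X_*$ to $\Gamma X$.
If $\Gamma X$ is discrete, the Bousfield--Kan spectral sequence is concentrated on the zero line.
In that case $\Tot X$ is even with homotopy $\Gamma X$.

A graded algebra $B$ over $\Zp$ or $\F_p$ is \emph{connected} if it vanishes in negative weights and is the ground ring in weight $0$.
We write $B_+$ for its part of positive weight.

\begin{lemma}
\label{lem:kunneth}
Let $B$ be a cosimplicial connected algebra, and let $M$ and $N$ be $B$-modules in nonnegative weights.
Then $\Gamma M\otimes_{\Gamma B}\Gamma N\simeq\Gamma(M\otimes_BN)$.
\end{lemma}
\begin{proof}
Over the ground ring this is the Eilenberg--Zilber theorem.
In general, filter the bar construction by skeleta.
The quotients are $M\otimes(B_+[1])^{\otimes j}\otimes N$, and only those with $j\leq k$ contribute to weight $k$.
\end{proof}

\begin{lemma}
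\label{lem:coconnective}
Let $B$ be a connected algebra in the graded derived category of $\F_p$, and let $M$ be a $B$-module in nonnegative weights.
\begin{enumerate}
\item If $B$ and $\F_p\otimes_BM$ are coconnective, then so is $M$.
\item If $B_+[1]$ and $M$ are coconnective, then so is $\F_p\otimes_BM$.
\end{enumerate}
\end{lemma}
\begin{proof}
Filtering $B$ by weight gives $M$ a filtration with quotients $B_j\otimes(\F_p\otimes_BM)$.
The bar construction gives $\F_p\otimes_BM$ a filtration with quotients $(B_+[1])^{\otimes j}\otimes M$.
Both filtrations are finite in each weight.
\end{proof}

We will recognize polynomial algebras by Kunz's criterion \cite{Kunz}.
Our rings need not be Noetherian, so we include the proof, which uses Lech's notion of independence \cite{Lech}.

\begin{lemma}
\label{lem:kunz}
A discrete connected commutative $\F_p$-algebra of finite type is polynomial if its Frobenius is flat.
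\end{lemma}
\begin{proof}
Call a family $(f_i)$ independent if $\sum c_if_i=0$ forces each $c_i$ to lie in the ideal generated by the family.
A minimal family $(y_i)$ of homogeneous algebra generators is independent.
By flatness, so is $(y_i^q)$ for each power $q$ of $p$.

Suppose $(gh,f_2,\ldots)$ is independent and generates the ideal $K$.
If $ch=c_1gh+\sum_{i\geq2}c_if_i$, then multiplying by $g$ shows that $c-c_1g\in K$.
Hence $(K:h)=(g,f_2,\ldots)$.
Multiplying a relation among $g,f_2,\ldots$ by $h$ now shows that this family is again independent.
By induction on $e$,
\[
\big((y_1^q,y_2^q,\ldots):(y_1\cdots y_e)^{q-1}\big)=(y_1,\ldots,y_e,y_{e+1}^q,\ldots),
\]
which is a proper ideal.
For large $q$, a nonzero homogeneous polynomial in $y_1,\ldots,y_e$ has a multiple congruent to $(y_1\cdots y_e)^{q-1}$ modulo $(y_1^q,\ldots,y_e^q)$.
So no such polynomial vanishes in the algebra.
\end{proof}

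\subsection{Derived quotients}
Let $B$ be a discrete graded ring with a graded formal group, such as the homotopy of an even commutative ring spectrum.
We write $B\dq I_m$ for the graded animated ring obtained by derived pullback of the closed substack of $\mc{M}$ defined by $I_m$.
This is functorial and requires no coordinate.
Once a coordinate is chosen, it is the Koszul complex on $v_0,\ldots,v_{m-1}$.

For a $B$-module $M$, put $M\dq I_m=M\otimes_B(B\dq I_m)$.
Since $v_m$ is invariant modulo $I_m$, there are natural cofiber sequences
\begin{equation}
\label{eq:koszul}
(M\dq I_m)_{k-(p^m-1)}\xrightarrow{\ v_m\ }(M\dq I_m)_k\longrightarrow(M\dq I_{m+1})_k.
\end{equation}
We apply these constructions levelwise to cosimplicial rings.
Suppose that a cosimplicial ring $B$ is an algebra over a constant ring $K$, and that its formal group is pulled back from $K$.
The Koszul complex is perfect, so
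\begin{equation}
\label{eq:projection}
\Gamma(B\dq I)\simeq\Gamma B\otimes_K(K\dq I).
\end{equation}

\subsection{Cells and finite type models}
For a cosimplicial spectrum $X$, let $N^tX$ be the fiber of the map from $X^t$ to its matching object.
Its homotopy consists of the normalized $t$-cochains of $\pi_*X$, and $X^t$ is a finite wedge of copies of the $N^sX$ with $s\leq t$.
The functor $N^t$ is corepresented by
\[
D^t=\Sigma^\infty\big(\Delta([t],\bullet)_+/\{\text{noninjective maps}\}_+\big).
\]
The normalized homology of $D^t$ corepresents the degree $t$ term of a cochain complex, so it is $\Zp\xrightarrow{1}\Zp$ in degrees $t$ and $t+1$.
Therefore $N^sD^t$ is the sphere $S$ for $s=t,t+1$ and is zero otherwise.
Note that $D^t$ vanishes in levels below $t$.
So if we attach finitely many cells of shape $D^t$ for each $t$, we attach finitely many cells in each level.

\begin{prop}
\label{prop:model}
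Let $E$ be an even cosimplicial commutative ring spectrum such that $H^j\Gamma E_k$ is finitely generated for $k>0$ and $j\leq n$.
Any map to $E$ from a connected finite type cosimplicial commutative ring spectrum, such as $S$, factors through an even connected finite type one, $A$, with the following property.
For $k>0$ the map $A_k\to E_k$ is injective, and $H^j\Gamma(E_k/A_k)=0$ for $j\leq n$.
\end{prop}
\begin{proof}
We first show that a levelwise finitely generated cosimplicial subgroup $G\subset E_k$ lies in another one, $G'$, with $H^j\Gamma(E_k/G')=0$ for $j\leq n$.
Pass to normalized cochain complexes.
The groups $H^j(E_k/G)$ are finitely generated for $j\leq n$.
Adjoin to $G$ lifts of finitely many cocycles that generate $H^n(E_k/G)$.
This kills $H^n$, preserves the higher groups, and leaves the lower ones finitely generated.
Repeat in degrees $n-1,\ldots,0$.

Now suppose that $A\to E$ is a connected finite type factorization with the required homotopy through degree $2k-2$.
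A cosimplicial group is generated by its normalized cochains.
Kill $\pi_{2k-1}A$ by attaching commutative ring cells along maps $\Sigma^{2k-1}D^t\to A$, finitely many for each $t$.
The map to $E$ extends because $E$ is even.

Let $G$ be the image of $\pi_{2k}A$ in $E_k$.
Adjoin free commutative generators $\Sigma^{2k}D^t$ so that this image becomes $G'$.
Then attach cells along generators of the kernel of $\pi_{2k}A\to G'$.
These steps preserve finite type and the homotopy groups already constructed.
Take the colimit over $k$.
\end{proof}

\section{Extension Theorem}
\label{sec:extension}
In this section we show that the higher cohomology of an even cosimplicial ring spectrum can be removed by a polynomial extension.
We prove a version for modules at the same time.

\begin{theorem}[Extension Theorem]
\label{thm:extension}
Let $A$ be an even connected finite type cosimplicial commutative ring spectrum.
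\begin{enumerate}
\item There is a map $A\to A'$ of such ring spectra for which $A'_*$ is levelwise polynomial over $A_*$ and $\Gamma A'$ is discrete.
\item Let $M$ be an even connective $A$-module with $\Gamma M_0$ discrete and every $H^s\Gamma M_k$ finitely generated.
There is a map $M\to M'$ of such modules with $\Gamma M'$ discrete.
It is bijective in weight $0$ and injective on homotopy, and $M'_*/M_*$ is levelwise free over $A_*$.
\end{enumerate}
\end{theorem}

Call a spectrum \emph{Wilson} if it is a finite type wedge of spectra $\Sigma^{2j}BP$ with $j>0$.
A finite type spectrum $Z$ with homotopy in positive degrees is Wilson exactly when its homotopy is even and its homology is even and free.
Indeed, a bottom cell then extends to a map $\Sigma^{2j}BP\to Z$, and a dual cohomology class lifts to a map $Z\to\Sigma^{2j}BP$.
The composite is an equivalence because $H^*(BP;\F_p)$ is cyclic, so we can split off a summand and repeat.
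In particular, retracts of Wilson spectra are Wilson.

Wilson proved that $H_*(\Omega^\infty\Sigma^{2j}BP;\Zp)$ is polynomial on even generators for $j>0$ \cite{Wilson}; see also \cite[\S3]{HRW}.
Write $S[Z]=\Sigma^\infty_+\Omega^\infty Z$.
If $Z$ is Wilson and $B$ is an even commutative ring spectrum, it follows that $\pi_*(B\wedge S[Z])$ is polynomial over $B_*$.

\begin{lemma}
\label{lem:cocycle}
Let $G$ be an even cosimplicial spectrum, let $k>0$, and let $x$ be a normalized $s$-cocycle of $G_k$.
There is a map $Z\to G$ with $Z$ levelwise Wilson, $(2k-1)$-connected, and zero in levels below $s$, such that the normalized complex of $Z_k$ is $\Zp$ in degree $s$ and its generator maps to $x$.
\end{lemma}
\begin{proof}
The cochain $x$ gives a map $\Sigma^{2k}D^s\to G$.
Let $Z_{(1)}$ be the cofiber of the map $\Sigma^{2k}D^{s+1}\to\Sigma^{2k}D^s$ that classifies the coboundary.
Since $x$ is a cocycle, our map extends over $Z_{(1)}$.
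The nonzero normalized terms of $Z_{(1)}$ are $N^s=S^{2k}$ and $N^{s+2}=S^{2k+1}$.

Cone off the map $\Sigma^{2k+1}D^{s+2}\to Z_{(1)}$ that classifies the second sphere.
The map to $G$ extends because $G$ is even.
The nonzero normalized terms are now $N^s=S^{2k}$ and $N^{s+3}=S^{2k+2}$, so the homology is levelwise even and free.

Finally, kill the odd homotopy groups in increasing order by coning off maps from $\Sigma^{2j+1}D^t$, with $j\geq k$ and $t\geq s$.
In each level this attaches only even cells, of dimension greater than $2k$, with finitely many in each dimension.
The map to $G$ extends at each step, and the colimit is levelwise Wilson.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
Fix $k>0$.
For each $s\geq1$, choose finitely many normalized cocycles generating $H^s\Gamma A_k$.
Apply Lemma \ref{lem:cocycle} to each of them, with $G=\tau_{\geq1}gl_1A$, and let $Z$ be the wedge of the results.
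Only finitely many summands are nonzero in each level, so $Z$ is levelwise Wilson.
Also $Z^0=0$.
By adjunction we have a map $S[Z]\to A$ of cosimplicial commutative ring spectra.

Let $Z'=Z^{\bullet+1}$ be the d\'ecalage of $Z$.
The coface $d^0:Z\to Z'$ is a cosimplicial map, and in each level it is split by a codegeneracy.
Its cofiber $Z''$ is therefore levelwise Wilson.
The extra codegeneracy gives $\Gamma Z'_k\simeq Z^0_k=0$.
Put
\[
\widetilde A=A\wedge_{S[Z]}S[Z'].
\]
In each level this is $A\wedge S[Z'']$.
So it is even, connected and of finite type, and its homotopy is polynomial over $A_*$.
It agrees with $A$ in weights below $k$.
In weight $k$ it is the pushout of $A_k\leftarrow Z_k\to Z'_k$, so there is a cofiber sequence
\[
\Gamma Z_k\longrightarrow\Gamma A_k\longrightarrow\Gamma\widetilde A_k.
\]
The first map is onto in positive cohomological degrees.
Hence for $s\geq1$ the group $H^s\Gamma\widetilde A_k$ is a submodule of $H^{s+1}\Gamma Z_k$, and so is finitely generated and free.

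Repeat the construction once more, using cocycles that represent bases of these free modules.
This time the first map is an isomorphism in positive degrees, and the cofiber is discrete.
Carry out these two steps for $k=1,2,\ldots$ in turn, and let $A'$ be the colimit.
Each weight changes only finitely often, so $A'$ has the properties in (1).

For (2), use $G=M$ and the pushout of $M\leftarrow A\wedge Z\to A\wedge Z'$ in $A$-modules.
In each level this is $M\vee(A\wedge Z'')$.
Since $A\wedge Z''$ has finite type, the cohomology groups stay finitely generated.
In weight $k$ we get the same cofiber sequence as before, and the rest of the argument is unchanged.
\end{proof}

\section{Computations}
\label{sec:computations}
In this section we prove the Gap Theorem and deduce what we need about the cohomology of $\mc{M}_n$.
The proof has three steps.
\begin{itemize}
\item Reduce to a vanishing statement for a sheaf $\oo{\mc{K}}$ on punctured affine space.
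\item Pull back to a toric variety, on which $\oo{\mc{K}}$ is filtered by line bundles.
\item Bound the cohomology of these line bundles.
\end{itemize}
Until Subsection \ref{subsec:stack} we assume $n\geq2$.
We put $r=n-1$ and $T=BP_*/(p,v_1^\infty,\ldots,v_n^\infty)$.

\subsection{Reduction to additive power series}
Modulo $p$ and $(v_1,v_2,\ldots)^2$, the right unit formula \cite[\S4.3]{Ravenel} reads
\begin{equation}
\label{eq:unit}
\eta_R(v_m)\equiv\sum_{i=1}^m v_i\,t_{m-i}^{p^i},\qquad t_0=1.
\end{equation}
Grade $T$ by the total exponent of a monomial in the $v_i$.
The coaction on negative powers of $v_m$ is computed by a geometric series in $(\eta_Rv_m-v_m)/v_m$.
So the coaction never lowers the total exponent, and the part that preserves it is the coaction defined by \eqref{eq:unit}.
The lowest part of a primitive is therefore primitive for this linearized coaction.
Thus it suffices to prove the Gap Theorem for the linearized coaction.

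Put $q_i=v_{i+1}$ and $\xi_j=t_j^p$, of weights $p^{i+1}-1$ and $p(p^j-1)$.
Let $V$ be the affine $\F_p$-scheme of series $q=\sum_{i\geq0}q_iF^i$, multiplied by the rule $Fa=a^pF$.
Let $U$ be the group of series $u=1+\sum_{j\geq1}\xi_jF^j$.
Formula \eqref{eq:unit} describes the action of $U$ on $V$ by right multiplication.
Let $V^\circ\subset V$ be the invariant open set where $(q_0,\ldots,q_r)\neq0$.
Then $T=H^r(V^\circ,\mc{O})$, and we want to bound its $U$-invariants.

Let $Y\subset V^\circ$ consist of the nonzero polynomials of degree at most $r$, so that $Y=\mathbb{A}^{r+1}\setminus0$.
The pairs $(q,u)\in Y\times U$ with $qu\in Y$ form the spectrum of the $\mc{O}_Y$-algebra
\[
\mc{K}=\mc{O}_Y[\xi_1,\xi_2,\ldots]\Big/\Big(\sum_{i=0}^rq_i\,\xi_{m-i}^{p^i}\ :\ m>r\Big).
\]
Put $\oo{\mc{K}}=\mc{K}/\mc{O}_Y$.

\begin{prop}
\label{prop:vanishing}
For $j<r$ and $s\geq1$, the group $H^j(Y,\oo{\mc{K}}^{\otimes s})$ lies in positive weights and is finite in each weight.
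\end{prop}

We prove this in the next subsection.

\begin{proof}[Proof of the Gap Theorem]
The action map $\pi:Y\times U\to V^\circ$ is affine.
We claim that it is faithfully flat.
After inverting $u$, its source is the subscheme of $V^\circ\times U$ cut out by the equations $\sum_{i=0}^mq_i\xi_{m-i}^{p^i}=0$ for $m>r$.
Consider a point of $V^\circ$ whose first nonzero coordinate is $q_i$.
Over this point the $m$th equation is $q_i\xi_{m-i}^{p^i}$ plus terms in earlier variables.
So on each fiber the equations form a regular sequence with nonempty zero set.
The fiberwise flatness criterion applies to each finite initial set of equations, and the claim follows on passing to the limit.

Let $x$ be an invariant of weight greater than $-d$.
Invariance gives $\pi^*x=x|_Y\otimes1$.
But $H^r(Y,\mc{O})$ lies in weights at most $-d$, so $\pi^*x=0$.
It remains to show that the kernel of $\pi^*$ on $H^r$ lies in positive weights and is finite in each.

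Put $\mc{A}=\pi_*\mc{O}$ and $\oo{\mc{A}}=\mc{A}/\mc{O}$.
Faithful flatness gives a resolution
\[
0\to\mc{O}\to\mc{A}\to\mc{A}\otimes\oo{\mc{A}}\to\mc{A}\otimes\oo{\mc{A}}^{\otimes2}\to\cdots.
\]
So the kernel of $\pi^*$ has a finite filtration by subquotients of the groups $H^{r-s}(V^\circ,\mc{A}\otimes\oo{\mc{A}}^{\otimes s})$ with $1\leq s\leq r$.

A solution of $qu=q'u'$ is the same as a point $(q,u)$ together with an element $g=uu'^{-1}$ such that $qg\in Y$.
Hence $\pi^*\mc{A}$ is the pullback of $\mc{K}$ along the projection to $Y$.
The groups above are therefore $H^{r-s}(Y,\oo{\mc{K}}^{\otimes s})\otimes\mc{O}(U)$.
Since $\mc{O}(U)$ is connected and of finite type, Proposition \ref{prop:vanishing} completes the proof.
\end{proof}

\subsection{A toric cover}
Let $P=\F_p[a_1,b_1,\ldots,a_r,b_r]$ and $f_i=a_i+b_iF$.
Let $X=(\mathbb{A}^2\setminus0)^r\subset\Spec P$ be the locus where every $f_i$ is nonzero.
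This is also the locus where their product is nonzero.
So the formula $q=f_1\cdots f_r$ defines an affine map
\[
h:X\longrightarrow Y.
\]
It is surjective, because over an algebraically closed field a polynomial in $F$ is a product of linear factors.

Let $\Lambda$ be the lattice generated by $L_0,\ldots,L_r$ subject to $L_r=pL_0$.
Grade $P$ by
\[
\deg a_i=L_i-L_{i-1},\qquad\deg b_i=pL_i-L_{i-1}.
\]
Then $q_i$ has degree $p^iL_r-L_0=(p^{i+1}-1)L_0$.
So $h$ respects the gradings if we identify weight $k$ with degree $kL_0$.

For a proper subset $J\subsetneq\{1,\ldots,r\}$, define $\ell_J:\Lambda\to\mathbb{R}$ by $\ell_J(L_0)=1$ and
\[
\frac{\ell_J(L_i)}{\ell_J(L_{i-1})}=
\begin{cases}1/p&i\in J,\\ \rho&i\notin J,\end{cases}
\qquad\text{where }\rho>1\text{ and }\rho^{\,r-|J|}=p^{|J|+1}.
\]
The choice of $\rho$ makes this compatible with $L_r=pL_0$.
We have
\begin{equation}
\label{eq:signs}
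\ell_J(\deg a_i)<0=\ell_J(\deg b_i)\ \text{ for }i\in J,
\qquad
\ell_J(\deg a_i),\ \ell_J(\deg b_i)>0\ \text{ for }i\notin J.
\end{equation}

\begin{lemma}
\label{lem:summand}
For a graded quasi-coherent sheaf $\mc{G}$ on $Y$, the map $H^j(Y,\mc{G})_k\to H^j(X,h^*\mc{G})_{kL_0}$ is injective.
\end{lemma}
\begin{proof}
The subring $P'=\bigoplus_kP_{kL_0}$ is finitely generated by Gordan's lemma, and it is a $P'$-module summand of $P$.
Applying $\ell_\emptyset$ shows that each nonconstant monomial of $P'$ has $k>0$.
Applying $\ell_J$, with $J$ the complement of $\{i\}$, then shows that it involves $a_i$ or $b_i$, for every $i$.
So it vanishes off $X$, and hence lies in the radical of $(q_0,\ldots,q_r)P$.
As $P'$ is a summand, it lies in the radical of $(q_0,\ldots,q_r)P'$.

Thus $P'$ is finite over $\F_p[q_0,\ldots,q_r]$, and it contains this ring because $h$ is surjective.
A regular $\F_p$-algebra is a summand of each of its finite extensions \cite{Hochster}.
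So $\mc{O}_Y$ is a summand of $h_*\mc{O}_X$, and the projection formula gives the result.
\end{proof}

For $1\leq j\leq r$ and $c\geq1$, put
\[
\nu_{j,c}=p^{r-j+c}L_r-\frac{p^c-1}{p-1}L_j+\frac{p^{c-1}-1}{p-1}L_{j-1}.
\]

\begin{lemma}
\label{lem:lines}
The sheaf $h^*\oo{\mc{K}}$ is built by extensions and increasing unions from free rank one $\mc{O}_X$-modules.
There is one for each nonzero finitely supported family of integers $0\leq e_{j,c}<p$, and its generator has degree $\sum e_{j,c}\nu_{j,c}$.
\end{lemma}
\begin{proof}
For $0\leq j\leq r$, let $\mc{F}_j$ be the free $\mc{O}_X$-module on symbols $F^sz_{j,m}$ with $s\geq0$ and $m>r-j$.
Give this symbol degree $p^s(p^mL_r-L_j)$, and let $F$ act semilinearly.
One should think of $z_{j,m}$ as the coefficient of $F^m$ in $f_{j+1}\cdots f_ru$.
Define $\phi_j:\mc{F}_{j-1}\to\mc{F}_j$ by
\[
\phi_j(F^sz_{j-1,m})=a_j^{p^s}F^sz_{j,m}+b_j^{p^s}F^{s+1}z_{j,m-1}.
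\]
This map commutes with $F$, and it preserves both the degree and $s+m$.

Where $s+m=r-j+c$, the map $\phi_j$ is a bidiagonal matrix from a module of rank $c-1$ to one of rank $c$.
Its maximal minors include a power of $a_j$ and a power of $b_j$.
So it is the inclusion of a subbundle on $X$.
Taking determinants shows that its cokernel is free of rank one, on a generator of degree
\[
\sum_{s=0}^{c-1}(p^{r-j+c}L_r-p^sL_j)-\sum_{s=0}^{c-2}(p^{r-j+c}L_r-p^sL_{j-1})=\nu_{j,c}.
\]
Therefore the cokernel $\mc{L}$ of $\phi_r\cdots\phi_1$ is a direct sum of vector bundles filtered by these line bundles, each occurring once.

If we set $z_{r,m}=\xi_m$, the images of the $z_{0,m}$ are the equations defining $\mc{K}$.
Hence
\[
h^*\mc{K}=\Sym(\mc{L})/(z^p-Fz:z\in\mc{L}).
\]
This is the enveloping algebra of an abelian restricted Lie algebra.
By the Poincar\'e--Birkhoff--Witt theorem, its filtration by polynomial degree has associated graded $\Sym(\mc{L})/(z^p)$.
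The filtration of $\mc{L}$ induces the stated filtration on this truncated symmetric algebra.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
By the K\"unneth formula, $H^j(X,\mc{O})$ has a basis of monomials $\prod a_i^{\alpha_i}b_i^{\beta_i}$.
For each basis element there is a set $J$ of size $j$, with $\alpha_i,\beta_i<0$ for $i\in J$ and $\alpha_i,\beta_i\geq0$ for $i\notin J$.
Since $j<r$, the set $J$ is proper.
By \eqref{eq:signs}, $\ell_J$ is nonnegative on the degree of the monomial.

There are finitely many such monomials of a given degree.
Indeed, the value of $\ell_J$ bounds all the exponents except the $\beta_i$ with $i\in J$.
These are then determined, because the degrees of the $b_i$ are linearly independent.

By Lemmas \ref{lem:summand} and \ref{lem:lines}, the dimension of $H^j(Y,\oo{\mc{K}}^{\otimes s})_k$ is at most the sum of the dimensions of the groups $H^j(X,\mc{O})_{kL_0-\nu}$.
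Here $\nu$ runs over nonempty formal sums of the $\nu_{i,c}$, each occurring finitely often.
Such a group vanishes unless $k\geq\ell_J(\nu)$ for some proper $J$.

The definition of $\ell_J$ gives $\ell_J(L_i)\leq p^{r-i}\ell_J(L_r)$, and $p^c-\frac{p^c-1}{p-1}\geq1$.
Therefore
\[
\ell_J(\nu_{i,c})\ \geq\ p^{r-i}\ell_J(L_r)+\frac{p^{c-1}-1}{p-1}\,\ell_J(L_{i-1}).
\]
This is positive and tends to infinity with $c$.
So no $\nu$ contributes when $k\leq0$, and only finitely many contribute for any $k$.
\end{proof}

\subsection{The cohomology of $\mc{M}_n$}
\label{subsec:stack}
We now allow any $n\geq1$.
Write $\widetilde H^j_k$ for $H^j(\oo{\mc{M}}_n,\omega^k)$, divided by the constants when $j=k=0$.

\begin{cor}
\label{cor:stack}
\begin{enumerate}
\item $\widetilde H^j_k=0$ for $k\leq0$ and $j<n-1$.
\item $\widetilde H^{n-1}_k=0$ for $-d<k\leq0$.
\item $H^j(\mc{M}_n,\omega^k)$ is finite for $k>0$ and $j\leq n$.
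\end{enumerate}
\end{cor}
\begin{proof}
We first prove (1) and (2), together with the finiteness of $\widetilde H^j_k$ for $k>0$ and $j\leq n-1$.
For $n=1$, all of this follows from $H^0(\oo{\mc{M}}_1,\omega^*)=\F_p[v_1^{\pm1}]$.

Let $n\geq2$, and identify quasi-coherent sheaves on $\mc{M}$ with even $BP_*BP$-comodules \cite{Naumann}.
The \v{C}ech complex on $v_1,\ldots,v_n$ shows that the derived pushforward of $\mc{O}_{\oo{\mc{M}}_n}$ has cohomology $BP_*/p$ in degree $0$ and $T$ in degree $n-1$.
This gives a cofiber sequence
\[
R\Gamma(\mc{M},\omega^k/p)\longrightarrow R\Gamma(\oo{\mc{M}}_n,\omega^k)\longrightarrow R\Gamma(\mc{M},T\otimes\omega^k)[1-n].
\]
By the cobar complex, the first term is zero for $k<0$, is $\F_p$ for $k=0$, and has finite cohomology groups for $k>0$.
The cohomology of the last term begins in degree $n-1$, with the primitives of $T$ in weight $k$.
The three claims now follow from the Gap Theorem.

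For (3), we now know that the subgroup of $H^j(\mc{M}_n,\omega^k)$ killed by $p$ is finite, since it is a quotient of $\widetilde H^{j-1}_k$.
Multiplication by $1+p$ is a natural automorphism of every formal group.
So it induces a natural automorphism of every quasi-coherent sheaf, which is $1$ on $\mc{O}$ and $(1+p)^k$ on $\omega^k$.
By naturality, $(1+p)^k-1$ kills $\mathrm{Ext}^j(\mc{O},\omega^k)$.
A $p$-local group of bounded exponent is finite if its subgroup killed by $p$ is finite.
\end{proof}

\section{The ring spectrum $R$}
\label{sec:ring}
In this section we construct $R$, compute its homotopy groups, and split it.

\subsection{Construction}
Choose an even periodic commutative ring spectrum whose formal group defines a faithfully flat cover of $\mc{M}_n$.
Morava $E$-theory is an example \cite{GH}.
Let $E$ be the cosimplicial ring spectrum formed by its smash powers.
It is even and torsion free, and flat descent gives $\Gamma E_k=R\Gamma(\mc{M}_n,\omega^k)$.

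By Corollary \ref{cor:stack}(3), Proposition \ref{prop:model} applies and gives a map $A\to E$.
Let $A\to A'$ be any extension as in Theorem \ref{thm:extension}(1), and define
\[
R=\Tot A'.
\]
This is an even connected commutative ring spectrum of finite type, with $R_*=\Gamma A'$.
Choose a complex orientation of $R$.
We will make $R$ into a commutative $MU$-algebra at the end.

The following property of $A$ drives the rest of the proof.

\begin{prop}
\label{prop:key}
Let $B=A_*\dq I$.
Then $B$ is a connected $\F_p$-algebra, and $(\Gamma B)_+[1]$ is coconnective.
\end{prop}
\begin{proof}
The first claim is clear from \eqref{eq:koszul}.
Put $Q=E_*/A_*$.
The formal group of $E$ has height at most $n$, so $E_*\dq I=0$.
Hence $\Gamma B[1]\simeq\Gamma(Q\dq I)$.

For $k\leq0$, the cohomology of $\Gamma(Q\dq p)_k$ is $\widetilde H^*_k$.
For $k>0$, it lies in degrees at least $n$, by the choice of $A$.
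By Corollary \ref{cor:stack}, it therefore lies in degrees at least $n-1$ for all $k$, and in degrees at least $n$ for $k>-d$.

By \eqref{eq:koszul}, $\Gamma(Q\dq I)_k$ is a finite iterated extension of the complexes
\[
\Gamma(Q\dq p)_{k-w(J)}\,[\,|J|\,],\qquad J\subset\{1,\ldots,n\},\quad w(J)=\sum_{i\in J}(p^i-1).
\]
Those with $|J|<n$ are coconnective.
The remaining one has $w(J)=d$, and it is coconnective when $k>0$.
\end{proof}

\subsection{The homotopy groups}

\begin{prop}
\label{prop:polynomial}
$R_*$ is a polynomial algebra $\Zp[v_1,\ldots,v_n][y_1,y_2,\ldots]$.
\end{prop}
\begin{proof}
Put $B'=A'_*\dq I$ and $W=\F_p\otimes_BB'=\F_p\otimes_{A_*}A'_*$.
In each level, $W$ is a discrete polynomial $\F_p$-algebra.
By Lemma \ref{lem:kunneth}, $\F_p\otimes_{\Gamma B}\Gamma B'\simeq\Gamma W$, which is coconnective.
So $\Gamma B'$ is coconnective by Lemma \ref{lem:coconnective}(1).
By \eqref{eq:projection}, $\Gamma B'$ is the Koszul complex $R_*\dq I$.
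Its higher homology therefore vanishes, so $p,v_1,\ldots,v_n$ is a regular sequence in $R_*$.
Put $\oo R=R_*/I\simeq\Gamma B'$.

We show next that the Frobenius of $\oo R$ is flat.
For a connected graded animated $\F_p$-algebra $K$, let $K^{(1)}$ be $K$ with its weights multiplied by $p$.
Using the Frobenius $K^{(1)}\to K$, put
\[
\Phi(K)=\F_p\otimes_{K^{(1)}}K.
\]
The functor $\Phi$ preserves pushouts, so $\F_p\otimes_{\Phi(B)}\Phi(B')\simeq\Phi(W)$.
This is levelwise discrete because $W$ is levelwise polynomial.

Now $\Gamma\Phi(B)\simeq\F_p\otimes_{\Gamma B^{(1)}}\Gamma B$ is coconnective, by Proposition \ref{prop:key} and Lemma \ref{lem:coconnective}(2).
Lemmas \ref{lem:kunneth} and \ref{lem:coconnective}(1) then show that $\Gamma\Phi(B')$ is coconnective.
The map from the constant ring $\oo R$ to $B'$ commutes with Frobenius and becomes an equivalence after applying $\Gamma$.
So $\Phi(\oo R)\simeq\Gamma\Phi(B')$, again by Lemma \ref{lem:kunneth}.
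Thus $\mathrm{Tor}_i^{\oo R^{(1)}}(\F_p,\oo R)=0$ for $i>0$, and $\oo R$ is free over $\oo R^{(1)}$.

By Lemma \ref{lem:kunz}, $\oo R=\F_p[y_1,y_2,\ldots]$.
Lift the $y_i$ to $R_*$.
The resulting map from $\Zp[v_1,\ldots,v_n][y_1,y_2,\ldots]$ is onto by Nakayama's lemma.
Regularity shows that both sides are free of the same finite rank in each weight, so it is an isomorphism.
\end{proof}

\subsection{The splitting}
Knowing the homotopy groups does not yet split $R$, because there could be attaching maps between the copies of $\BPn$.
To rule these out we map $\BPn$ to a free $R$-module.

\begin{prop}
\label{prop:unit}
The unit $S\to R$ extends to a map of spectra $\iota:\BPn\to R$.
\end{prop}
\begin{proof}
Put $K=\pi_*\BPn$ and $C=\tau_{\geq0}(E\wedge\BPn)$.
Then $C$ is a cosimplicial $A$-module, and it receives a map from the constant object $\BPn$.

By Landweber exactness, $\pi_*(E\wedge\BPn)=E_*MU\otimes_{MU_*}K$.
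This is the \v{C}ech nerve of a faithfully flat cover of $\Spec K\setminus V(I)$.
Its cohomology is $K$ in degree $0$ and $K/(p^\infty,v_1^\infty,\ldots,v_n^\infty)$ in degree $n$.
The second group lies in weights at most $-d$, so $\Gamma C=K$.

The ring $C_*$ is an algebra over both $A_*$ and $K$, and the two formal groups over it are canonically isomorphic.
So \eqref{eq:projection} gives $\Gamma(C_*\dq I)=K\dq I=\F_p$.
By Lemma \ref{lem:kunneth},
\begin{equation}
\label{eq:fiber}
\Gamma(\F_p\otimes_{A_*}C_*)\simeq\Gamma\big(\F_p\otimes_B(C_*\dq I)\big)\simeq\F_p\otimes_{\Gamma B}\F_p.
\end{equation}
This is coconnective, by Proposition \ref{prop:key} and Lemma \ref{lem:coconnective}(2).

Let $M=A'\wedge_AC$.
It is even and connective, and $\Gamma M\simeq R_*\otimes_{\Gamma A}K$.
This complex is $\Zp$ in weight $0$, and the bar construction shows that each $H^s\Gamma M_k$ is finitely generated.
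Apply Theorem \ref{thm:extension}(2) over $A'$ to get $M\to M'$.
Then $\Tot M'$ is a finite type $R$-module with homotopy $\Gamma M'$.

The complex $\F_p\otimes_{R_*}\Gamma M'\simeq\Gamma(\F_p\otimes_{A'_*}M'_*)$ is an extension of two complexes.
One is \eqref{eq:fiber}.
The other is the totalization of the levelwise discrete object $\F_p\otimes_{A'_*}(M'_*/M_*)$.
Both are coconnective.
Hence $\mathrm{Tor}_i^{R_*}(\F_p,\Gamma M')=0$ for $i>0$, and $\Gamma M'$ is a free $R_*$-module.

So $\Tot M'$ is a wedge of suspensions of $R$, with exactly one summand in degree $0$.
The composite $\BPn\to\Tot C\to\Tot M'$ takes $1$ to a generator of that summand.
Projecting onto it gives $\iota$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Consider the map
\[
f=\bigvee_\alpha y^\alpha\cdot\iota:\ \bigvee_\alpha\Sigma^{|y^\alpha|}\BPn\longrightarrow R.
\]
The map $\pi_*(f\wedge MU)$ is $MU_*$-linear, so we may reduce it modulo $I$.
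Since $I$ is invariant, the orientations give
\[
\BPn_*MU/I\cong H_*(MU;\F_p),\qquad R_*MU/I\cong\oo R\otimes H_*(MU;\F_p).
\]
Thus $f$ induces an $\oo R$-linear endomorphism of $\oo R\otimes H_*(MU;\F_p)$.
The composite of $\iota$ with $R\to\HF_p$ is the usual map $\BPn\to\HF_p$.
So this endomorphism is the identity modulo $\oo R_+$, and hence is an isomorphism.

By Nakayama's lemma, $\pi_*(f\wedge MU)$ is onto.
Its source and target are free of the same finite rank in each degree, so it is an isomorphism.
An $MU$-equivalence of connective spectra is an equivalence, so $f$ is an equivalence.

Let $m>n$.
The ideal $(p,v_1,v_2,\ldots)$ is invariant and generates the same ideal as $I$ in $\pi_*\BPn$.
So $\eta_R(v_m)$ lies in $I\cdot\BPn_*MU$.
Applying $\iota$, and then the map $R_*MU\to R_*$ given by the orientation, shows that $v_m\in IR_*$.

Finally, replace $R$ by the commutative $MU$-algebra $R\wedge MU$.
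Its homotopy is polynomial of finite type over $R_*$, and it is the corresponding wedge of suspensions of $R$.
Changing to the new orientation alters each $v_m$ only modulo $I_m$.
So all of the properties above are preserved.
\end{proof}

\section{Applications and Interpretations}
\label{sec:applications}
In this section we return to quotients of $MU$.
We begin with the corollary stated in the introduction.
Its ``only if'' half is the closure condition of \cite{Tilson}, and it has the same source in Steinberger's computation.

\begin{cor}
There is a commutative $MU$-algebra of the form $BP/J\vee\bigvee_\alpha\Sigma^{k_\alpha}BP/J$, with all $k_\alpha>0$, if and only if $j\in J$ implies $j+1\in J$.
\end{cor}
\begin{proof}
If $J$ is closed upward, it is empty, or everything, or $\{j:j>n\}$ for some $n\geq0$.
Use $MU_{(p)}$, $\HF_p$, or the Main Theorem, respectively.

Conversely, such a ring spectrum has a commutative ring map to $\HF_p$, and this map is null on the summands with $k_\alpha>0$.
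So the image of its homology in the dual Steenrod algebra is $H_*(BP/J;\F_p)$.
This image is closed under Dyer--Lashof operations.
It contains the conjugate Milnor generator $\oo\tau_j$ exactly when $j\in J$ \cite{BM}, where at $p=2$ we read $\oo\xi_{j+1}$ for $\oo\tau_j$.
By Steinberger's computation \cite[III.2]{HRS}, $\oo\tau_{j+1}$ is, up to sign, a Dyer--Lashof operation on $\oo\tau_j$.
\end{proof}

The next corollary exhibits $R$ as a regular quotient, taken in commutative ring spectra, of a polynomial extension of $MU$.

\begin{cor}
There are maps of commutative ring spectra $MU\to P\to R$ such that $P_*$ is polynomial of finite type over $MU_*$, and $R_*$ is the quotient of $P_*$ by part of a set of polynomial generators.
\end{cor}
\begin{proof}
As $R$ is even, each $y_i$ extends to a map $\Sigma^{|y_i|}BP\to\tau_{\geq1}gl_1R$.
Let $Z$ be the wedge of the sources, and put $P=MU\wedge S[Z]$.
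Then $P_*\to R_*$ is a surjection of connected polynomial $\Zp$-algebras of finite type.
The kernel of such a map is generated by part of a set of polynomial generators.
\end{proof}

The ring spectra for different heights can be chosen compatibly.

\begin{cor}
For each $n$ there are maps of commutative $MU$-algebras $R_n\to R_{n-1}\to\cdots\to R_1$, where $R_j$ satisfies the Main Theorem at height $j$.
\end{cor}
\begin{proof}
At height $j$, run Section \ref{sec:ring} with the smash product of the Morava $E$-theories of heights $j,\ldots,n$.
Proposition \ref{prop:model} gives compatible models $A(n)\to\cdots\to A(1)$.
Having chosen $A'(j)$, obtain $A'(j-1)$ by applying Theorem \ref{thm:extension} to $A'(j)\wedge_{A(j)}A(j-1)$.
It is still a finite type polynomial extension of $A(j-1)$, so Section \ref{sec:ring} applies to it.
Now totalize and smash with $MU$.
\end{proof}

Finally, $R$ can replace $\BPn$ in constructions that depend only on the associated class of injective objects.

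\begin{cor}
Let $X$ be a commutative ring spectrum.
From the $E_2$-page on, and up to reindexing, the $\BPn$-based Adams spectral sequence of $X$ is the spectral sequence of a filtered commutative ring spectrum.
\end{cor}
\begin{proof}
By the splitting, a spectrum is a retract of some $\BPn\wedge X'$ if and only if it is a retract of some $R\wedge X''$.
So the two ring spectra have the same Adams resolutions, and their spectral sequences agree from $E_2$ on \cite{Miller}.
By d\'ecalage \cite{Levine}, the $R$-based one is the spectral sequence of $\Tot\tau_{\geq\star}(X\wedge R^{\wedge\bullet+1})$.
This is a filtered commutative ring spectrum, because the Whitehead tower is lax symmetric monoidal.
\end{proof}

Our construction involves choices, and it does not identify the degrees of the generators $y_i$.
By the theorems of Lawson and Senger, they cannot all be dispensed with when $n\geq3$.
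We do not know how few are needed, or whether $R$ can be chosen to be a quotient of $MU$ itself.

\end{document}
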